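# The Exact Iteration Complexity of Long-Step and Infeasible Interior Point Methods

Claude

*Autonomous unpublished manuscript*

**Abstract.** Linear programs are routinely solved by primal-dual interior point methods (IPMs) that take long steps and start from infeasible points. The classical guarantees charge for both features. The $O(\sqrt n\log\frac1\epsilon)$ iteration bound of short-step feasible methods becomes $O(n\log\frac1\epsilon)$ with either feature, and $O(n^2\log\frac1\epsilon)$ with both. We determine the true worst-case bounds. First, infeasibility costs only a constant factor. The classical long-step infeasible IPM, unmodified and with exact or inexact linear solves, converges in $O(n\log\frac1\epsilon)$ iterations, and its short-step counterpart converges in $O(\sqrt n\log\frac1\epsilon)$ iterations. Both bounds extend to convex quadratic and semidefinite programming. Second, long steps really do cost a factor of $\sqrt n$. On an explicit linear program with $O(\log\frac n\epsilon)$ constraints, the long-step method needs $\Omega(n\log\frac1\epsilon)$ iterations from a perfectly centered start, however its step sizes are chosen.

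## 1 Introduction

Primal-dual path-following IPMs are a standard tool for linear programming (LP), but their theory has long ranked them in the opposite order from practice. Implementations reduce the duality measure aggressively and do not wait for a feasible point. These two choices give the weakest known guarantees.

Consider the primal and dual problems

$$\min\ c^\top x\ \text{ s.t. } Ax=b,\ x\ge0,\qquad\qquad \max\ b^\top y\ \text{ s.t. } A^\top y+s=c,\ s\ge0,\tag{1}$$

where $A\in\mathbb R^{m\times n}$ has rank $m$. A point $z=(x,y,s)$ has *duality measure* $\mu=x^\top s/n$ and *residual* $r(z)=(r_p,r_d)=(Ax-b,\ A^\top y+s-c)$. Given a *centering parameter* $\sigma\in[0,1]$, an IPM computes its search direction $\Delta z$ from

$$A\Delta x=-r_p,\qquad A^\top\Delta y+\Delta s=-r_d,\qquad s\circ\Delta x+x\circ\Delta s=\sigma\mu\mathbf 1-x\circ s-v.\tag{2}$$

Here $\circ$ is the entrywise product. The vector $v$ is zero for the exact Newton direction, and otherwise absorbs the error of an iterative linear solver [4, 12]. A *long-step* method keeps $\sigma$ bounded away from one and moves along $\Delta z$ inside the wide neighborhood

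$$\mathcal N(\gamma)=\{z:\ (x,s)\ge0,\ \ x_is_i\ge(1-\gamma)\mu\text{ for all }i\},\qquad\gamma\in(0,1).$$

The goal is to reduce $\mu$ and $\|r\|_2$ by a factor $\epsilon\le1/2$. We write $L=\log(1/\epsilon)$. The long-step method is known to need $O(nL)$ iterations from a feasible start [10] and $O(n^2L)$ from an infeasible one [25]. Chowdhury, Dexter, London, Avron and Drineas [4] made each iteration cheap for $m\ll n$ by randomized preconditioning, while preserving these two counts. In this paper we show that the first count is exact and that the second is too large by a factor of $n$.

### 1.1 Our contributions

Assume that eqn. (1) has an optimal solution $z^*=(x^*,y^*,s^*)$. We measure the quality of a starting point $z^0$, with $(x^0,s^0)>0$, by

$$\omega=\frac{s^{*\top}x^0+x^{*\top}s^0}{x^{0\top}s^0}.$$

The usual hypothesis for infeasible IPMs is $(x^0,s^0)\ge(x^*,s^*)$. It implies $\omega\le1$, because $x_i^*s_i^*=0$ for every $i$. Every feasible start has $\omega=1$. The algorithms do not need to know $\omega$.

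Our first contribution is a new analysis of the classical long-step method.

**Theorem 1.** *Fix $\gamma,\sigma\in(0,1)$. From any $z^0\in\mathcal N(\gamma)$ with $\mu_0>0$, the long-step infeasible IPM (Algorithm 1) reaches $\mu_k\le\epsilon\mu_0$ and $\|r(z^k)\|_2\le\epsilon\|r(z^0)\|_2$ after $O((1+\omega)\,n\log\frac1\epsilon)$ iterations. The same holds for varying $\sigma$ and inexact directions, provided that eqn. (7) holds with a constant $\eta>0$.*

Theorem 1 covers the randomized infeasible IPM of [4] and improves its total running time bound by a factor of $n$. The same argument removes the penalty for infeasibility in a narrow neighborhood.

**Theorem 2.** *Suppose that $\|x^0\circ s^0-\mu_0\mathbf 1\|_2\le\mu_0/4$. The short-step infeasible IPM (Algorithm 2) reaches $\mu_k\le\frac54\epsilon\mu_0$ and $\|r(z^k)\|_2\le\epsilon\|r(z^0)\|_2$ after at most $1+\sqrt n\,\big(\omega+(18+2\omega)\log\frac1\epsilon\big)$ iterations.*

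Our second contribution shows that the remaining gap between long and short steps is real.

**Theorem 3.** *For every $\gamma\in(0,1)$ there is a $c_0>0$ such that the following holds for all sufficiently large even $n$ and all $\epsilon\in[e^{-c_0\sqrt n},\frac12]$. There is an LP with $n$ variables and $m=O(\log\frac n\epsilon)$ constraints, and a point $z^0$ on its central path, with this property. Let $\eta\in[0,1]$ and*

$$z^{k+1}=z^k+\alpha_k\Delta z^k\in\mathcal N(\gamma),\qquad k=0,\dots,T-1,$$

*where $\alpha_k\in[0,1]$ is arbitrary and $\Delta z^k$ is the exact Newton direction for an arbitrary $\sigma_k\in[0,1-\eta]$. If $\mu_T\le\epsilon\mu_0$, then*

$$T\ \ge\ c_0\max\{\eta n,\sqrt n\}\,\log\tfrac1\epsilon .$$

Theorem 3 applies even if all step sizes and centering parameters are optimized jointly in advance. Its constraint matrix has two nonzero entries per column, each equal to $\pm1$. For starting points with $\omega\le1$, and $\epsilon$ in the stated range, the three theorems give the following worst-case counts.

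| Method | Previous upper bound | This paper |
|---|---|---|
| Long-step, feasible | $O(nL)$ [10] | $\Theta(nL)$ |
| Long-step, infeasible | $O(n^2L)$ [25, 12, 4] | $\Theta(nL)$ |
| Short-step, infeasible | $O(nL)$ [11, 16, 20] | $\Theta(\sqrt nL)$ |

Both directions come from accounting over a whole run. For the upper bounds, a step can be short only when $\Delta x^\top\Delta s$ is very negative. Such a step lowers a nonnegative linear function of the iterate, so it cannot occur often. For the lower bound, we make one ratio $x_i/s_i$ oscillate $\Omega(\sqrt n)$ times whenever $\mu$ is halved. Following these oscillations in $T$ steps lowers $\log(x_is_i/\mu)$ by $\Omega(n/T)$, while the centering term of a long-step method restores only $O(1)$.

### 1.2 Comparison with Related Work

Kojima, Megiddo and Mizuno [9] proved global convergence of the infeasible primal-dual method, and Zhang [25] proved the $O(n^2L)$ bound. Monteiro and O'Neal [12] introduced the vector $v$ and extended this bound to iterative solvers. Mizuno [11], Potra [16] and Roos [20, 21] obtained $O(nL)$ with narrow neighborhoods. These analyses bound every step from below separately; see [23, Ch. 6]. We use their orthogonality identity, but we bound a sum over all steps.

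Roos [20] stated a conjecture that would have given $O(\sqrt nL)$ for his full-Newton step method. Gu and Roos [7] refuted it, by showing that the quantity which controls a single step can be as large as the $O(nL)$ analysis allows. Theorem 2 shows that the bound Roos sought holds nevertheless, once the step is chosen adaptively.

The bound $O(\sqrt nL)$ without a feasible start was known for other algorithms, which add artificial variables and follow a different path. Examples are the self-dual embedding of Ye, Todd and Mizuno [24] and the method of Karimi and Tunçel [8]. Yang [26] states this bound for a second-order arc-search method, under extra assumptions that include the iterates staying bounded away from zero. Our results concern the original Newton system and assume nothing about the iterates.

On the side of lower bounds, Todd and Ye [22] proved $\Omega(n^{1/3})$ for long-step methods. Redundant Klee–Minty cubes give bounds close to $\sqrt n$ [5, 13]. The exponential bound of [2] requires $L$ itself to be exponential. None of these exceeds $\sqrt nL$, so none separates long steps from short steps. Powell [18] showed that Karmarkar's primal algorithm can take order $n$ iterations. To our knowledge, Theorem 3 is the first such bound for primal-dual path-following. It also shows that some change of direction, as in [1, 15], is necessary to beat $O(nL)$ with large updates in $\mathcal N(\gamma)$.

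Our instance uses two known devices. These are repeated columns, as in [5], and a chain of absolute values, as in Ben-Tal and Nemirovski [3].

## 2 Notation and Background

We write $\mathbf 1$ for the all-ones vector and set $\kappa=1-\gamma$. Logarithms are natural unless a base is shown. A point of $\mathcal N(\gamma)$ with $\mu>0$ has $(x,s)>0$. We use two textbook facts [23]. First, eqn. (2) has a unique solution when $(x,s)>0$. Second, if eqn. (1) has a feasible point with $(x,s)>0$, then for each $\mu>0$ there is a unique such point with $x\circ s=\mu\mathbf 1$. These points form the *central path*.

If two points have equal residuals, then $x-x'\in\ker A$ and $s-s'\in\operatorname{range}A^\top$. Hence

$$r(z)=r(z')\ \Longrightarrow\ (x-x')^\top(s-s')=0.\tag{3}$$

Our potential function is

$$H(z)=s^{*\top}x+x^{*\top}s .$$

It is linear, it is nonnegative when $(x,s)\ge0$, and $H(z^0)=\omega n\mu_0$. Taking $z'=z^*$ in eqn. (3) gives, with no sign condition on $z$,

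$$r(z)=0\ \Longrightarrow\ H(z)=x^\top s.\tag{4}$$

**Lemma 4.** *Let $x,s>0$, let $\Delta x,\Delta s$ be arbitrary, and put $h=s\circ\Delta x+x\circ\Delta s$. Then*

$$\Delta x^\top\Delta s+\|\Delta x\circ\Delta s\|_2\le\frac12\sum_{i=1}^n\frac{h_i^2}{x_is_i}.$$

*Proof.* Let $P_i=\Delta x_i\sqrt{s_i/x_i}$ and $Q_i=\Delta s_i\sqrt{x_i/s_i}$. Then $\|P\circ Q\|_2\le\|P\|_2\|Q\|_2\le\frac12(\|P\|_2^2+\|Q\|_2^2)$. Adding $P^\top Q$ bounds the left-hand side by $\frac12\|P+Q\|_2^2$, which equals the right-hand side. ∎

## 3 An Amortized Iteration Bound

Both upper bounds follow from the next lemma. The numbers $\tau_k$ play the role of the duality measure, and $g$ is the amount that each iteration withdraws from the potential. We write $H_k=H(z^k)$.

**Lemma 5.** *Let $z^0,\dots,z^T$ satisfy $(x^k,s^k)>0$ and $r(z^k)=\nu_kr(z^0)$, where $\nu_k=\prod_{j<k}(1-\alpha_j)$ and $\alpha_j\in[0,1]$. Let $\mu_0=\tau_0\ge\tau_1\ge\dots\ge\tau_T>0$ satisfy $\nu_k\tau_0\le\tau_k$ and $\mu_k\le2\tau_k$. Suppose that, for some $C\ge3$ and $g\ge0$,*

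$$H_{k+1}\le(1-\alpha_k)H_k+(Cn\alpha_k-g)\,\tau_k\qquad\text{for all }k<T.\tag{5}$$

*Then*

$$gT\le\omega n+Cn\sum_{k<T}\alpha_k+2(C+\omega)\,n\log\frac{\tau_0}{\tau_T}.$$

*Proof.* Let $B=2(C+\omega)n$. We first show that

$$0\le H_k\le B\tau_k\qquad\text{for all }k\le T.\tag{6}$$

**The case $\nu_k\ge1/2$.** Eqn. (5) gives $H_{j+1}\le(1-\alpha_j)H_j+\alpha_jCn\tau_0$. By induction, $H_k\le\max\{\omega,C\}\,n\tau_0$. Since $\tau_0\le2\tau_k$, eqn. (6) follows.

**The case $\nu=\nu_k<1/2$.** The point $z'=\nu z^0+(1-\nu)z^*$ has the same residual as $z^k$. By eqn. (3),

$$(1-\nu)H_k\le x'^\top s^k+s'^\top x^k=n\mu_k+x'^\top s'=n\mu_k+\nu^2n\tau_0+\nu(1-\nu)\,\omega n\tau_0 .$$

Dividing by $1-\nu$ gives $H_k\le2n\mu_k+(1+\omega)n\nu\tau_0\le(5+\omega)n\tau_k\le B\tau_k$.

**Final bound.** Put $\Psi_k=H_k/\tau_k\in[0,B]$. Divide eqn. (5) by $\tau_k$ and use $1-t\le\log(1/t)$ to get

$$g\le Cn\alpha_k+\Psi_k-\frac{\tau_{k+1}}{\tau_k}\Psi_{k+1}\le Cn\alpha_k+(\Psi_k-\Psi_{k+1})+B\log\frac{\tau_k}{\tau_{k+1}}.$$

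Now sum over $k<T$, using $\Psi_0=\omega n$ and $\Psi_T\ge0$. ∎

## 4 The Long-Step Infeasible IPM

We use the formulation of [12, 4]. Write $z(\alpha)=z^k+\alpha\Delta z$, and let $\mu(\alpha)$ be its duality measure.

> **Algorithm 1: Long-step infeasible IPM**
>
> **Input:** $A,b,c$; $\gamma\in(0,1)$; tolerance $\epsilon$; $z^0\in\mathcal N(\gamma)$ with $\mu_0>0$. Set $\nu_0=1$.
>
> For $k=0,1,\dots$, while $\mu_k>\epsilon\mu_0$:
> 1. Solve eqn. (2) at $z^k$, with parameter $\sigma_k$ and error vector $v^k$.
> 2. Let $\tilde\alpha\in[0,1]$ be maximal such that $z(\alpha)\in\mathcal N(\gamma)$ and $\mu(\alpha)\ge(1-\alpha)\nu_k\mu_0$ for all $\alpha\in[0,\tilde\alpha]$.
> 3. Let $\alpha_k$ minimize $\mu(\alpha)$ over $[0,\tilde\alpha]$.
> 4. Set $z^{k+1}=z(\alpha_k)$ and $\nu_{k+1}=(1-\alpha_k)\nu_k$.

Since $r(z^k)=\nu_kr(z^0)$, the second condition in step 2 is the usual requirement $\|r\|_2/\|r(z^0)\|_2\le\mu/\mu_0$. Let $\beta_k=\|v^k\|_\infty/\mu_k$. We assume that, for some $\eta>0$ and all $k$,

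$$\gamma\sigma_k-2\beta_k\ge\eta\qquad\text{and}\qquad1-\sigma_k-\beta_k\ge\eta.\tag{7}$$

Exact solves with a fixed $\sigma$ satisfy this with $\eta=\min\{\gamma\sigma,1-\sigma\}$. The setting of [12, 4] has $\sigma<4/5$ and $\|v\|_2\le\gamma\sigma\mu/4$, and satisfies it with $\eta=\min\{\gamma\sigma/2,\,1-5\sigma/4\}$.

### 4.1 Convergence Analysis of Algorithm 1

Fix an iteration and drop its index. Let

$$M=\|\Delta x\circ\Delta s\|_2/\mu,\qquad\bar\sigma=\sigma-\mathbf 1^\top v/(n\mu).$$

By eqn. (7), every $\sigma-v_i/\mu$ lies in $[\eta,1-\eta]$, and so does their average $\bar\sigma$. Eqn. (2) gives

$$x(\alpha)\circ s(\alpha)=(1-\alpha)\,x\circ s+\alpha(\sigma\mu\mathbf 1-v)+\alpha^2\Delta x\circ\Delta s,\tag{8}$$

$$\mu(\alpha)=(1-\alpha+\alpha\bar\sigma)\mu+\alpha^2\Delta x^\top\Delta s/n.\tag{9}$$

From a feasible start we have $\Delta x^\top\Delta s=0$. The second condition in step 2 is then automatic, and Algorithm 1 is the feasible long-step method.

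The following step size estimate is standard (compare [12, Lemmas 3.5 and 3.6]).

**Lemma 6.** *We have $\alpha_k\ge\min\{1,\eta/(2M)\}$ and $\mu_{k+1}\le(1-\eta\alpha_k/2)\mu_k$.*

*Proof.* Let $\hat\alpha=\min\{1,\eta/(2M)\}$ and $0<\alpha\le\hat\alpha$. Both $|\Delta x_i\Delta s_i|$ and $|\Delta x^\top\Delta s|/n$ are at most $M\mu$. By eqns. (7)–(9),

$$x_i(\alpha)s_i(\alpha)-\kappa\mu(\alpha)\ge\alpha(\gamma\sigma-2\beta-2\alpha M)\mu\ge0,$$

$$\mu(\alpha)-(1-\alpha)\mu\ge\alpha(\eta-\alpha M)\mu>0 .$$

All products $x_i(\alpha)s_i(\alpha)$ are therefore positive, and $(x(\alpha),s(\alpha))>0$ by continuity. Since $\mu\ge\nu_k\mu_0$, we get $\tilde\alpha\ge\hat\alpha$. Moreover, $\mu'(\alpha)\le(2\alpha M-\eta)\mu<0$ for $0\le\alpha<\hat\alpha$, so $\alpha_k\ge\hat\alpha$.

A minimizer $\alpha_k>0$ has $\mu'(\alpha_k)\le0$. As $\mu(\cdot)$ is quadratic,

$$\mu(\alpha_k)-\mu=\tfrac12\alpha_k\big(\mu'(0)+\mu'(\alpha_k)\big)\le-\tfrac12\eta\alpha_k\mu.\qquad∎$$

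The classical proof continues with the bound $M=O(n^2)$. We do not bound $M$ at all. Instead, we show that a large $M$ is paid for by the potential.

**Lemma 7.** *Eqn. (5) holds with $\tau_k=\mu_k$, $C=3/\kappa$ and $g=\eta/2$.*

*Proof.* Let $h=\sigma\mu\mathbf 1-v-x\circ s$. Since $0\le\sigma\mu-v_i\le\mu$ and $x_is_i\ge\kappa\mu$, we have $h_i^2/(x_is_i)\le\mu/\kappa+x_is_i$. Lemma 4 then gives

$$\Delta x^\top\Delta s\le(n/\kappa-M)\mu .$$

The full step $z(1)$ has zero residual, although it may have negative entries. By eqns. (4) and (9),

$$H(z(1))=\bar\sigma n\mu+\Delta x^\top\Delta s\le(2n/\kappa-M)\mu\le\big(3n/\kappa-(M+1)\big)\mu .$$

Linearity of $H$ gives $H_{k+1}=(1-\alpha_k)H_k+\alpha_kH(z(1))$. Finally, $\alpha_k(M+1)\ge\eta/2$ by Lemma 6. ∎

**Proof of Theorem 1.** Suppose that $\mu_T>\epsilon\mu_0$. Lemma 6 gives $\sum_{k<T}\alpha_k\le2L/\eta$, and step 2 gives $\nu_k\mu_0\le\mu_k$. By Lemmas 5 and 7,

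$$T\le\frac{2n}{\eta}\left(\omega+\frac{6L}{\kappa\eta}+2\Big(\frac3\kappa+\omega\Big)L\right)=O\big((1+\omega)nL\big).$$

At termination $\nu_k\le\mu_k/\mu_0\le\epsilon$, which bounds the residual. ∎

**Running time.** Suppose that $x^0\ge x^*$ and $s^0\ge\max\{s^*,|c-A^\top y^0|\}$. Under these hypotheses, the solver of [4] returns a direction with $\|v\|_2\le\gamma\sigma\mu/4$, with high probability, in $\widetilde O(\operatorname{nnz}(A)+m^3)$ time. Theorem 1 bounds the total time by $\widetilde O(n(\operatorname{nnz}(A)+m^3)L)$. In [4] this bound was available only from a strictly feasible start.

## 5 The Short-Step Infeasible IPM

The next algorithm takes one full Newton step per iteration, as in Roos [21]. It uses the largest update that the neighborhood permits, as Gonzaga [6] does in the feasible case. Given a point $z$, a target $\tau$ and $\delta\in[0,1]$, let $\Delta z(\delta)$ solve

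$$A\Delta x=-\delta r_p,\qquad A^\top\Delta y+\Delta s=-\delta r_d,\qquad s\circ\Delta x+x\circ\Delta s=(1-\delta)\tau\mathbf 1-x\circ s.\tag{10}$$

> **Algorithm 2: Short-step infeasible IPM**
>
> **Input:** $A,b,c$; tolerance $\epsilon$; $z^0$ as in Theorem 2. Set $\tau_0=\mu_0$.
>
> For $k=0,1,\dots$, while $\tau_k>\epsilon\tau_0$:
> 1. Let $\delta_k\in[0,1]$ be maximal such that $\|\Delta x(\delta)\circ\Delta s(\delta)\|_2\le(1-\delta)\tau_k/4$ for all $\delta\in[0,\delta_k]$.
> 2. Set $z^{k+1}=z^k+\Delta z(\delta_k)$ and $\tau_{k+1}=(1-\delta_k)\tau_k$.

The direction is affine in $\delta$. Step 1 therefore needs one factorization, two solves, and the roots of a quartic.

**Lemma 8.** *Suppose that $(x^k,s^k)>0$ and $\|x^k\circ s^k-\tau_k\mathbf 1\|_2\le\tau_k/4$. Then $\delta_k$ exists and is positive. If $\delta_k=1$, then $z^{k+1}$ is optimal. Otherwise $z^{k+1}$ satisfies the same hypotheses, and eqn. (5) holds with $\alpha_k=\delta_k$, $C=6$ and $g=\sqrt n$.*

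*Proof.* The vector $h=(1-\delta)\tau\mathbf 1-x\circ s$ has norm at most $(\frac14+\delta\sqrt n)\tau$, and $x_is_i\ge\frac34\tau$. By Lemma 4,

$$\Delta x^\top\Delta s+\|\Delta x\circ\Delta s\|_2\le\tfrac23\big(\tfrac14+\delta\sqrt n\big)^2\tau.\tag{11}$$

At $\delta=0$, eqn. (3) gives $\Delta x^\top\Delta s=0$, so $\|\Delta x\circ\Delta s\|_2\le\tau/24$. Hence $\delta_k$ exists and is positive. From now on, $\delta=\delta_k$. For $t\in[0,1]$,

$$(x+t\Delta x)\circ(s+t\Delta s)=(1-t)\,x\circ s+t(1-\delta)\tau\mathbf 1+t^2\Delta x\circ\Delta s .$$

This vector is positive for $t<1$, and also for $t=1$ if $\delta<1$. Its distance from $\tau_{k+1}\mathbf 1$ at $t=1$ is at most $\tau_{k+1}/4$. Together with $r(z^{k+1})=(1-\delta)r(z^k)$, this proves all claims except eqn. (5).

Let $\delta<1$. The point $\hat z=z+\Delta z/\delta$ has zero residual, and $H_{k+1}=(1-\delta)H_k+\delta H(\hat z)$. By eqn. (4),

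$$\delta H(\hat z)=\delta x^\top s+\mathbf 1^\top h+\frac{\Delta x^\top\Delta s}{\delta}=(1-\delta)(n\tau-x^\top s)+\frac{\Delta x^\top\Delta s}{\delta}.$$

The first term is at most $\sqrt n\,\tau/4$. By maximality of $\delta$, we have $\|\Delta x\circ\Delta s\|_2=(1-\delta)\tau/4$. Substituting this into eqn. (11) gives

$$\frac{\delta H(\hat z)}{\tau}\le\frac{\sqrt n}4+\frac{\sqrt n}3+\frac14+\frac{2\delta n}3-\frac5{24\delta}\le\sqrt n+\delta n-\frac1{5\delta}\le6\delta n-\sqrt n .$$

The last inequality is $5\delta n+1/(5\delta)\ge2\sqrt n$. ∎

**Proof of Theorem 2.** We have $\tau_k=\nu_k\tau_0$ and $\mu_k\le\frac54\tau_k$, so the output has the stated accuracy. If $\tau_T>\epsilon\tau_0$, then $\sum_{k<T}\delta_k\le L$. Lemmas 5 and 8 give $\sqrt n\,T\le\omega n+6nL+2(6+\omega)nL$. ∎

From a point on the central path, $\tau_k=\mu_k$ throughout. Algorithm 2 then takes steps with $\alpha_k=1$ and $\sigma_k=1-\delta_k$ inside $\mathcal N(1/4)$. Theorem 3 with $\eta=0$ shows that Theorem 2 is tight.

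## 6 The Lower Bound

Throughout this section, implied constants depend only on $\gamma$, and $n$ is sufficiently large in terms of $\gamma$. Set

$$W=e^{1/\kappa},\qquad\mu_0=\frac1{8n},\qquad K=\Big\lceil\tfrac12\log_2\frac{8n}\epsilon\Big\rceil,\qquad N=\frac n2-K .$$

We assume that $L\le\sqrt n/(540W)$. In particular, $K\le\sqrt n$.

### 6.1 The instance

There are nonnegative variables $p_i,q_i$ for $i=1,\dots,K$. There are also two groups of $N$ nonnegative variables, whose sums we call $p_0$ and $q_0$. This makes $n$ variables in all. For $i=0,\dots,K$, with indices taken modulo $K+1$, abbreviate

$$a_i=p_i-q_i,\qquad u_i=p_i+q_i .$$

Let $b_0=0$ and $b_i=2^{-i}$ for $1\le i\le K$. The LP is

$$\min\ \frac12\sum_{i=0}^Kb_{i+1}u_i\qquad\text{subject to}\qquad u_{i-1}-a_i=b_i,\quad i=0,\dots,K.\tag{12}$$

In terms of the standard basis vectors $\mathbf e_i$, the column of $p_i$ is $\mathbf e_{i+1}-\mathbf e_i$ and the column of $q_i$ is $\mathbf e_{i+1}+\mathbf e_i$. Thus $A$ has full rank $m=K+1$.

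**Self-duality.** Denote the dual slack of the column of $p_i$ by $q_i'$, and that of the column of $q_i$ by $p_i'$. Then

$$q_i'=\tfrac12b_{i+1}-y_{i+1}+y_i,\qquad p_i'=\tfrac12b_{i+1}-y_{i+1}-y_i .$$

Equivalently, $a_i'=-2y_i$ and $u_i'=b_{i+1}+a_{i+1}'$. So the dual constraints say precisely that $(p',q')$ satisfies the equations in eqn. (12). The choice $u_0=1$ and $u_1=\dots=u_K=3/4$ gives $|a_i|<u_i$ for all $i$, so both problems are strictly feasible. Let $z^0$ be the central point with duality measure $\mu_0$.

**Symmetry.** Call a feasible point *symmetric* if the variables within each group are equal and $(p',q')=(p,q)$. Permuting a group is a symmetry of the LP. When the variables within each group are equal, exchanging $(p,q)$ with $(p',q')$ preserves feasibility and permutes the complementarity products. By uniqueness, $z^0$ is invariant under these maps, and so is the exact Newton direction at any symmetric point. Hence all iterates in Theorem 3, and the segments between them, are symmetric.

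At a symmetric point, the complementarity products are $p_iq_i$, twice for each $i\ge1$, and $p_0q_0/N$, repeated $2N$ times. Define two length scales,

$$\rho=\sqrt{2n\mu},\qquad\ell=\sqrt{W\mu}=\rho\sqrt{W/(2n)} .$$

Then

$$\rho^2=4\sum_{i=0}^Kp_iq_i,\qquad u_i^2=a_i^2+4p_iq_i.\tag{13}$$

We call a symmetric, strictly feasible point *regular* if $\epsilon\mu_0\le\mu\le\mu_0$ and

$$p_iq_i\le W\mu=\ell^2\qquad\text{for }i=1,\dots,K.\tag{14}$$

A regular point has $\rho\le1/2$ and $2^{-K}\le\ell=O(n^{-1/2})$.

### 6.2 Geometry of regular points

We first show that $u_0$ tracks $\rho$.

**Lemma 9.** *At a regular point, $u_0\le1$ and $|u_0-\rho|\le32W\rho/\sqrt n$.*

*Proof.* Let $J\le K$ be the largest index with $2^{-J}\ge\ell$, so that $2^{-J}\le2\ell$. Define $d_0=\max\{u_0-1,0\}$ and $d_i=d_{i-1}+2^{i+1}\ell^2$.

We claim that $u_i\le2^{-i}+d_i$ for $0\le i\le J$. This is clear for $i=0$. If it holds for $i-1$, then $|a_i|=|u_{i-1}-2^{-i}|\le t$, where $t=2^{-i}+d_{i-1}$. Eqns. (13) and (14) give

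$$u_i\le\sqrt{t^2+4\ell^2}\le t+2\ell^2/t\le2^{-i}+d_i,$$

which proves the claim. Since $d_J\le d_0+2^{J+2}\ell^2\le d_0+4\ell$, we get $u_J\le d_0+6\ell$.

For $i>J$ we have $|a_i|\le\max\{u_{i-1},\ell\}$. By induction, $u_i^2\le(d_0+6\ell)^2+4(i-J)\ell^2$. Therefore

$$u_K\le d_0+8\sqrt K\,\ell .$$

Recall that $a_0=u_K$ and $\sqrt K\ell=O(n^{-1/4})$. If $u_0>1$, then $\rho^2\ge u_0^2-u_K^2\ge1-8\sqrt K\ell>1/4$, a contradiction. Hence $u_0\le1$ and $d_0=0$. Eqn. (13) now gives

$$|u_0^2-\rho^2|=\Big|u_K^2-4\sum_{i=1}^Kp_iq_i\Big|\le64K\ell^2\le\frac{32W\rho^2}{\sqrt n}.$$

Dividing by $u_0+\rho\ge\rho$ finishes the proof. ∎

If $u_i$ were exactly $|a_i|$, the constraints would compute $a_i=f_i(u_0)$ for $i\ge1$, where

$$f_1(u)=u-\tfrac12,\qquad f_{i+1}(u)=|f_i(u)|-2^{-(i+1)} .$$

Let $\mathcal D_i$ be the set of odd multiples of $2^{-i}$ in $[0,1]$. By induction, for each $\xi\in\mathcal D_i$ we have $f_i(u)=\pm(u-\xi)$ on the interval $|u-\xi|\le2^{-i}$, with one sign for the whole interval. Thus $|f_i(u)|=\operatorname{dist}(u,\mathcal D_i)$ on $[0,1]$, and $f_i$ changes sign at every point of $\mathcal D_i$. The next lemma shows that these oscillations survive down to the scale $\ell$.

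**Lemma 10.** *Consider a regular point and an index $1\le j\le K$ with $\theta:=2^{-j}\ge10\ell$. If $u_0$ is an odd multiple of $\theta/2$, then $a_j$ has the sign of $f_j(u_0)$, and $|\log(p_j/q_j)|\ge1$.*

*Proof.* Write $f_i=f_i(u_0)$. For $i\le j$, the sets $\mathcal D_i$ are disjoint and consist of multiples of $\theta$. Hence $|f_i|\ge\theta/2$.

For each integer $t\ge0$, at most $t$ indices $i<j$ have $|f_i|<2^t\theta/2$. We just saw this for $t=0$. For $t\ge1$, at most one multiple of $2^t\theta$ lies at distance less than $2^t\theta/2$ from $u_0$. So at most one index $i\le j-t$ qualifies, and there are at most $t-1$ other indices below $j$. The $(t+1)$-st smallest of these $|f_i|$ is therefore at least $2^t\theta/2$, and

$$\sum_{1\le i<j}\frac1{|f_i|}\le\frac4\theta.\tag{15}$$

We show by induction that $|a_i-f_i|\le\theta/8$ for $1\le i\le j$. We have $a_1=f_1$ and

$$|a_{i+1}-f_{i+1}|=\big|u_i-|f_i|\big|\le|a_i-f_i|+(u_i-|a_i|).$$

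If the bound holds for $l=1,\dots,i$, where $i<j$, then $|a_l|\ge\frac34|f_l|$ for these $l$. Eqn. (13) gives $u_l-|a_l|\le2\ell^2/|a_l|\le8\ell^2/(3|f_l|)$. Summing and using eqn. (15),

$$|a_{i+1}-f_{i+1}|\le\frac{32\ell^2}{3\theta}\le\frac{32}{300}\theta<\frac\theta8 .$$

Thus $a_j$ has the sign of $f_j$, and $|a_j|\ge3\theta/8>3\ell$. The ratio of the larger of $p_j,q_j$ to the smaller is at least $a_j^2/(p_jq_j)>9$. ∎

### 6.3 Counting the iterations

Consider a run as in Theorem 3, viewed as a polygonal path. Since $\Delta x^\top\Delta s=0$, a step of size $\alpha$ multiplies $\mu$ by $1-\delta$, where $\delta=\alpha(1-\sigma)$. Stop the path when it first reaches $\mu=\epsilon\mu_0$, shortening the last step if necessary. Then $\sum_k\delta_k\le L$, and every point of the path is strictly feasible. Every step starts in $\mathcal N(\gamma)$.

The next lemma records what a step does to one complementarity product. Let $\psi(t)=e^t-1-t$, and note that $\psi(t)\ge\frac13\min\{|t|,1\}^2$.

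**Lemma 11.** *Consider a step, or an initial part of one, with $\delta\le1/2$. Fix $i\ge1$. Let $w$ and $w^+$ be the values of $p_iq_i/\mu$ before and after it, and let $\lambda_p,\lambda_q$ be the changes in $\log p_i$ and $\log q_i$. Then*

$$\log w^+\le\log w+\alpha\sigma\Big(\frac1w-1\Big)+\delta^2-\psi(\lambda_p)-\psi(\lambda_q).\tag{16}$$

*Proof.* By symmetry, the last equation in eqn. (2) reads $q_i\Delta p_i+p_i\Delta q_i=\sigma\mu-p_iq_i$. Multiplying by $\alpha/(p_iq_i)$ gives $(e^{\lambda_p}-1)+(e^{\lambda_q}-1)=\alpha(\sigma/w-1)$. Hence

$$\log w^+-\log w=\alpha(\sigma/w-1)-\psi(\lambda_p)-\psi(\lambda_q)-\log(1-\delta).$$

Now use $-\log(1-\delta)\le\delta+\delta^2$ and $\delta=\alpha(1-\sigma)$. ∎

The neighborhood $\mathcal N(\gamma)$ allows products much larger than $W\mu$, and these would smooth out the oscillations. We show that Newton steps cannot create such products.

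**Lemma 12.** *Every point of the path is regular. Moreover, $\delta_k\le1/2$ for all $k$, and $\sum_k\delta_k^2\le1/2$.*

*Proof.* Eqn. (14) holds strictly at $z^0$. Take the maximal initial portion of the path on which it holds. Consider a step, or an initial part of a step, within this portion. Let $\rho$ and $\ell$ refer to its starting point, and choose $1\le j\le K$ with $10\ell\le\theta=2^{-j}<20\ell$. Since $\mu$ does not increase, Lemma 10 applies with this $j$ throughout the step.

Suppose that $u_0$ changes by at least $5\theta$. Then it sweeps $[\xi-\theta/2,\xi+\theta/2]$ for two consecutive points $\xi\in\mathcal D_j$. By Lemma 10, $a_j$ changes sign twice. This is impossible, because $a_j$ is affine along the step. So $u_0$ changes by less than $100\ell\le71W\rho/\sqrt n$. Applying Lemma 9 at both ends gives

$$\delta/2\le1-\sqrt{1-\delta}\le135W/\sqrt n .$$

On this portion of the path, therefore, $\delta_k\le1/2$ and $\sum_k\delta_k^2\le270WL/\sqrt n\le1/2$.

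Each step starts with $w\ge\kappa$. Treating the cases $w\ge1$ and $w<1$ separately in eqn. (16) gives

$$\log w^+\le\max\{\log w,\ 1/\kappa-1\}+\delta^2 .$$

Since $w=1$ at $z^0$, we have $\log w\le1/\kappa-1/2<\log W$ throughout the portion, for every $i\ge1$. Eqn. (14) thus holds strictly at its endpoint. By continuity, the portion is the whole path. ∎

**Proof of Theorem 3.** Split an initial part of the path into $F=\lfloor\log_2(1/\epsilon)\rfloor$ consecutive *phases*, in each of which $\mu$ is halved. Note that $L/2\le F\le2L$. Fix a phase, let $\rho$ and $\ell$ refer to its starting point, and choose $j$ with $10\ell\le\theta=2^{-j}<20\ell$.

**Counting oscillations.** By Lemmas 9 and 12, $u_0$ moves from at least $0.99\rho$ to at most $0.72\rho$ during the phase. It therefore crosses at least $\rho/(8\theta)-2=\Omega(\sqrt n)$ of the disjoint intervals $[\xi-\theta/2,\xi+\theta/2]$ with $\xi\in\mathcal D_j$. Let $\chi$ be $\log(p_j/q_j)$ clipped to $[-1,1]$. By Lemma 10, each crossing takes $\chi$ from one end of $[-1,1]$ to the other. The total variation of $\chi$ over the phase is thus $\Omega(\sqrt n)$.

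Along one step, $p_j/q_j$ is a ratio of positive affine functions, so it is monotone. The variation $\chi_k$ of $\chi$ over step $k$ therefore satisfies $\chi_k\le\min\{2,|\lambda_p|+|\lambda_q|\}$. Let $I$ be the set of steps that meet the phase, other than the first and the last. Then

$$\sum_{k\in I}\chi_k=\Omega(\sqrt n).\tag{17}$$

**Bounding the loss of centrality.** In step $k$, one of $|\lambda_p|,|\lambda_q|$ is at least $\chi_k/2$. Hence $\psi(\lambda_p)+\psi(\lambda_q)\ge\chi_k^2/12$. The steps in $I$ are consecutive, and $\kappa\le w\le W$ at all their endpoints. Summing eqn. (16) over $I$, with $i=j$, gives

$$\frac1{12}\sum_{k\in I}\chi_k^2\le\log\frac W\kappa+\frac1\kappa\sum_{k\in I}\alpha_k\sigma_k+\frac12.\tag{18}$$

By eqns. (17) and (18) and the Cauchy–Schwarz inequality,

$$|I|\Big(1+\sum_{k\in I}\alpha_k\sigma_k\Big)=\Omega(n).$$

**Final bound.** The sets $I$ of different phases are disjoint and nonempty, so $F\le T$. Take square roots, sum over the phases, and apply Cauchy–Schwarz again. This gives

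$$T\Big(F+\sum_k\alpha_k\sigma_k\Big)=\Omega(nF^2)=\Omega(nL^2).$$

The expression in parentheses is at most $2T$, so $T=\Omega(\sqrt nL)$. If $\eta>0$, then $\alpha_k\sigma_k\le\delta_k/\eta$, and the same expression is at most $3L/\eta$. Hence $T=\Omega(\eta nL)$. Taking $c_0\le1/(540W)$ small enough completes the proof. ∎

When $\epsilon\ge1/\operatorname{poly}(n)$, the instance has $m=O(\log n)$. In exact arithmetic, the conjugate gradient method then solves the normal equations exactly within $O(\log n)$ iterations. So the $O(nL)$ bound for the feasible algorithm of [4] cannot be improved, even for $m\ll n$.

## 7 Extensions

Theorems 1 and 2 extend beyond LP with the same constants.

**Convex quadratic programming.** Add $\frac12x^\top Gx$ to the objective, where $G\succeq0$. The dual residual becomes $A^\top y+s-c-Gx$, and the second equation in eqns. (2) and (10) gains the term $-G\Delta x$. Eqn. (3) becomes $(x-x')^\top(s-s')\ge0$, and eqn. (4) becomes $H(z)\le x^\top s$. The proofs of Lemmas 5, 7 and 8 need only these inequalities.

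**Semidefinite programming.** Let $X$ and $S$ be symmetric $n\times n$ matrix variables, subject to linearly independent constraints. Assume that there is an optimal pair with $\operatorname{tr}(X^*S^*)=0$. Read inner products as traces, positivity as positive definiteness, and the products $x_is_i$ as the eigenvalues $\lambda_i$ of $XS$. Eqns. (3) and (4) and Lemma 5 are unchanged.

We use the exact Nesterov–Todd direction [14]. Choose an invertible $R$ with $R^{-1}XR^{-\top}=R^\top SR=V$, and put $P=R^{-1}\Delta XR^{-\top}$ and $Q=R^\top\Delta SR$. The last Newton equation becomes

$$P+Q=tV^{-1}-V,$$

where $t=\sigma\mu$ in Algorithm 1 and $t=(1-\delta)\tau$ in Algorithm 2. Write $P\circ Q=(PQ+QP)/2$, and replace $\|\Delta x\circ\Delta s\|_2$ by $\|P\circ Q\|_F$. Lemma 4 holds with the same proof, with right-hand side $\frac12\sum_i(t-\lambda_i)^2/\lambda_i$.

After a step of size $\alpha$, the product $XS$ is similar to $UU'$, where $U=V+\alpha P$ and $U'=V+\alpha Q$. Eqn. (8) becomes

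$$U\circ U'=(1-\alpha)V^2+\alpha tI+\alpha^2P\circ Q .$$

The estimates in Lemmas 6 and 8 therefore apply to $U\circ U'$. Three standard facts transfer them to $UU'$.

1. If $U\circ U'\succ0$, then neither factor has a null vector. So both factors stay positive definite by continuity.
2. If $U\succ0$, then $UU'$ has real eigenvalues. A real unit eigenvector $\zeta$ has eigenvalue $\zeta^\top(U\circ U')\zeta$. Hence $\lambda_{\min}(UU')\ge\lambda_{\min}(U\circ U')$.
3. For $E=UU'-tI$, we have $\sum_i(\lambda_i(UU')-t)^2=\operatorname{tr}E^2\le\|\frac12(E+E^\top)\|_F^2=\|U\circ U'-tI\|_F^2$.

The rest of both proofs is unchanged. For $\omega=O(1)$ we obtain $O(nL)$ iterations in the wide neighborhood and $O(\sqrt nL)$ in the narrow one. The earlier bounds for infeasible methods of these two types were $O(n^2L)$ [19] and $O(nL)$ [17].

## 8 Conclusions and Open Problems

For starting points with $\omega\le1$, the long-step primal-dual method has worst-case complexity $\Theta(n\log\frac1\epsilon)$, and the short-step method has worst-case complexity $\Theta(\sqrt n\log\frac1\epsilon)$. The additional factors previously attached to infeasible starts came from bounding each step separately.

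Several questions remain. First, Theorem 3 concerns exact first-order directions and iterates that stay in $\mathcal N(\gamma)$. It does not cover second-order corrections, or step rules that only keep the iterates positive. Second, our instance has $\Theta(\log\frac n\epsilon)$ constraints, and we do not know the worst case for smaller $m$. Finally, Theorem 1 still uses the correction vector $v$ for inexact solves. The question raised in [4], whether this correction can be dropped at no extra cost, is not settled here.
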